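\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label={\rm(\roman*)}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sq}{\subseteq}
\newcommand{\bs}[1]{\boldsymbol{#1}}
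\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\tn}{\widetilde{\nu}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dlog}{dlog}

\title{The $V$-filtration and the minimal exponent modulo $p^m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorem of Hara and Yoshida computes the multiplier ideals of a complex hypersurface from its reductions modulo large primes $p$. We show that reduction modulo $p^{m+1}$ computes the Kashiwara--Malgrange $V$-filtration up to Hodge level $m$, with the level recorded by the power of $p$. This gives Frobenius formulas for Hodge ideals and higher multiplier ideals. It also shows that the minimal exponent is obtained from the Frobenius formula for the log canonical threshold by replacing powers with divided powers. As applications in characteristic zero, we prove a subadditivity theorem for higher multiplier ideals, and we bound the minimal exponent of a singular point by the log canonical threshold of $(x_1\partial_1f,\dots,x_n\partial_nf)$.
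\end{abstract}

\maketitle

\section{Introduction}

Let $f\in R:=\C[x_1,\dots,x_n]$ be a nonzero polynomial vanishing at the origin, and let $b_{f,0}(s)$ be its Bernstein--Sato polynomial there. The largest root of $b_{f,0}(s)$ is $-\lct_0(f)$, and it can be found by reduction modulo $p$. To recall how, assume for now that $f$ has integer coefficients. For an ideal $\fa\sq\mathbb F_p[x_1,\dots,x_n]$, let $\cC(\fa)$ be the smallest ideal $\fb$ with $\fa\sq\fb^{[p]}$. The theorem of Hara and Yoshida \cite{HY} (see also \cite{BMS,MTW}) implies that, for fixed $\beta\geq0$ and large $p$, the multiplier ideal $\cJ(f^\beta)$ reduces to $\cC(f^{\lceil\beta p\rceil})$. In particular,
\begin{equation}\label{eq-HY}
\lct_0(f)=\lim_{p\to\infty}\frac{\nu_f(p)}{p},\qquad \nu_f(p):=\max\{a\mid f^a\notin(p,x_1^p,\dots,x_n^p)\}.
\end{equation}

These methods do not reach past $-1$. Musta\c{t}\u{a}, Takagi, and Watanabe observed that their $\nu$-invariants miss the root $-n/2$ of a nondegenerate quadric \cite[Section~4]{MTW}, and Bitoun proved that Bernstein--Sato roots in characteristic $p$ lie in $[-1,0)$ \cite{Bit}. Bitoun and Quinlan-Gallego asked for a theory that includes smaller roots, and built a Bernstein--Sato theory over $\Z/p^{m+1}$ \cite{BQ}. They found that its negative roots are the same as for $m=0$.

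In characteristic zero, the missing information is carried by the Hodge filtration on the Kashiwara--Malgrange $V$-filtration. Put
\[
\delta_j:=(-1)^j\binom{s}{j}f^{-j}\bs{f^s}\ \in\ R[f^{-1},s]\bs{f^s}.
\]
The $V$-filtration lives on $\bigoplus_jR\delta_j$, and we write $V^{>\beta}_{\leq k}$ for the part of $V^{>\beta}$ that involves only $\delta_0,\dots,\delta_k$. For $k=0$ this is $\cJ(f^\beta)$ \cite{BS}. For general $k$ it determines the Hodge ideals \cite{MP1}, and its $\delta_k$-coefficients form the higher multiplier ideal $\cJ_k(f^\beta)$ \cite{Sa3,SY}. The associated threshold is Saito's minimal exponent $\ta_0(f)$, the negative of the largest root of $b_{f,0}(s)/(s+1)$. This leads to two questions.

\begin{enumerate}[label={\rm(\arabic*)}]
\item Which Frobenius construction gives $V^{>\beta}_{\leq k}$ for $k>0$?
\item What replaces $\nu_f(p)$ in \eqref{eq-HY} if one wants $\ta_0(f)$ as the limit?
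\end{enumerate}

We answer both, for arbitrary singularities. The ingredients are those of \cite{BQ}, but we use a single Frobenius and a large prime, and we treat the exponent of $f$ as $ps+r$ with $s$ a variable. Let $R_m:=(\Z/p^{m+1})[x_1,\dots,x_n]$ with $p>m$, and let $F$ be a lift of Frobenius. For $\phi\in\Hom_{R_m}(F_*R_m,R_m)$, the binomial theorem gives a meaning to
\[
\phi(f^r\bs{f^{ps}})=\sum_{j=0}^m\phi\big(f^r(F(f)-f^p)^j\big)\,\delta_j.
\]
Let $T_m(f,r)$ be the smallest $R_m$-submodule of $R_m[f^{-1},s]\bs{f^s}$ that contains these elements and is stable under $ps$ and $p\partial_1,\dots,p\partial_n$. For $m=0$ it is the test ideal $\cC(f^r)$.

\begin{theorem}[\textit{cf.} Theorem~\ref{thm-main} and Corollary~\ref{cor-main}]\label{thm-A}
Fix $m\geq0$ and $\beta\in[0,1)$. For every large enough prime $p$, we have
\[
T_m(f,\lceil\beta p\rceil)=V^{>\beta}_{\leq0}+pV^{>\beta}_{\leq1}+\dots+p^mV^{>\beta}_{\leq m}\pmod{p^{m+1}}.
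\]
The elements of this module that are divisible by $p^m$ in $R_m[f^{-1},s]\bs{f^s}$ form $p^mV^{>\beta}_{\leq m}$.
\end{theorem}

Specializing $s$ gives a formula for Hodge ideals (Corollary~\ref{cor-Hodge}). Taking leading coefficients gives a formula that only involves $f$ modulo $p^2$. Set $\Delta(f):=(F(f)-f^p)/p$.

\begin{theorem}[\textit{cf.} Theorem~\ref{thm-higher}]
Fix $k\geq0$ and $\beta\in[0,1)$. For every large enough prime $p$, the mod-$p$ reduction of $\cJ_k(f^\beta)$ is
\[
\cC\Big(f^{\lceil\beta p\rceil}\cdot\big(\Delta(f),\,f^p,\,(\partial_1f)^p,\dots,(\partial_nf)^p\big)^k\Big).
\]
\end{theorem}

For question (2), note that $\nu_f(p)$ is the largest $a$ such that some partial derivative of $f^a$, of any order, has a value at the origin that is prime to $p$. Define $\tn_f(p)$ in the same way, with $f^a/a!$ in place of $f^a$.

\begin{theorem}[\textit{cf.} Theorem~\ref{thm-minexp}]
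Suppose that $f$ is singular at the origin. For every large enough prime $p$, the number $\tn_f(p)-p\,\ta_0(f)$ is a root of $b_{f,0}(s)/(s+1)$. In particular,
\[
\ta_0(f)=\lim_{p\to\infty}\frac{\tn_f(p)}{p}.
\]
\end{theorem}

The integer $\tn_f(p)$ is one of the level-one $\nu$-invariants of \cite{BQ}, taken modulo $p^{\lceil\ta_0(f)\rceil}$. These invariants therefore do detect roots smaller than $-1$, including the root $-n/2$ of the quadric. We also obtain a Fedder-type criterion for higher rational singularities. Our results concern large primes, and we do not treat the question of multiplicities raised in \cite{BQ}.

The formulas above make Frobenius arguments available for these Hodge-theoretic invariants. We use them to prove the following statements for polynomials with complex coefficients. Let $\fn:=(x_1,\dots,x_n)$.

\begin{theorem}[\textit{cf.} Theorems~\ref{thm-subadd} and~\ref{thm-upper}]\leavevmode
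\begin{enumerate}
\item If $k,l\geq0$ and $\beta,\gamma\geq0$ with $\beta+\gamma<1$, then $\cJ_{k+l}(f^{\beta+\gamma})\sq\cJ_k(f^\beta)\cdot\cJ_l(f^\gamma)$.
\item If $f\in\fn^2$, then $\ta_0(f)\leq\lct_0(x_1\partial_1f,\dots,x_n\partial_nf)\leq\lct_0\big(\fn\cdot(\partial_1f,\dots,\partial_nf)\big)$.
\item If $f\in\fa\fb$ for ideals $\fa,\fb\sq\fn$, then $\ta_0(f)\leq\lct_0(\fa\fb)$.
\end{enumerate}
\end{theorem}

As far as we know, the inequality between the outer terms of (ii) was proposed as a question by Dano Kim; see \cite{Mus} for questions on minimal exponents.

Let us describe the closest earlier work. That divisibility of Frobenius determines a Hodge filtration is the content of Mazur's theorem \cite{Maz}. Dodd extended that theorem to Hodge modules of geometric origin, including local cohomology, using gauges over arithmetic differential operators \cite{Dod}. Theorem~\ref{thm-A} follows the same principle. What it adds is the $V$-filtration, with its index read from $r/p$, and explicit generators that do not involve a resolution. Kawakami and Witaszek introduced Frobenius analogues of higher Du Bois and higher rational singularities through Cartier operators on differential forms \cite{KW1,KW2}. For complex hypersurfaces, those two classes record the position of $\ta_0(f)$ relative to the integers. The element $\Delta(f)$ occurs in the Jacobian criterion of Hochster and Jeffries \cite{HJ} and in the criteria for quasi-$F$-splitting of \cite{KTY}. Expanding a Cartier operator in powers of $F(f)-f^p$ is a technique from Dwork theory; see \cite{BV}.

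Our proof follows the plan of Hara \cite{Har}, which combines the method of Deligne and Illusie \cite{DI} with Serre vanishing on a log resolution. It requires a twisted logarithmic version of \cite{DI} modulo $p^{m+1}$. We prove this version directly, using ideas from the Cartier transform \cite{OV}, its description by exponential twisting \cite{LSZ}, and its lifts \cite{Shi,Xu}.

\section{Preliminaries and notation}

Throughout, $R$ is a smooth $\C$-domain of dimension $n\geq1$ and $f\in R$ is nonzero. We put $X:=\Spec R$ and $U:=\Spec R[f^{-1}]$. Cohomology of a complex of sheaves means hypercohomology.

\subsection{Basics on the $V$-filtration}

Let $M:=R[f^{-1},s]\bs{f^s}$. The direct image of $\cO_X$ along the graph of $f$ is the submodule $\bigoplus_jR\delta_j\sq M$, with $\delta_j$ corresponding to $\partial_t^j\delta/j!$. We index its $V$-filtration so that $s+\alpha$ is nilpotent on $V^\alpha/V^{>\alpha}$. For real $\beta\in[0,1)$, we set
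\[
V^{>\beta}:=\bigcup_{\alpha>\beta}V^\alpha,\qquad V^{>\beta}_{\leq k}:=\{u\in V^{>\beta}\mid\deg_su\leq k\},\qquad
\cJ_k(f^\beta):=\Big\{v_k\ \Big|\ \sum_{j\leq k}v_j\delta_j\in V^{>\beta}\Big\}.
\]
We define $V^\alpha_{\leq k}$ similarly. The function $\beta\mapsto V^{>\beta}$ takes finitely many values on $[0,1)$ and is constant just to the right of each point. Just to the left of a rational $\alpha\in(0,1]$, its value is $V^\alpha$.

We use two known facts. The first is due to Saito \cite[(1.3.8)]{Sa3}; see also \cite[Theorem~2.5]{CM}. At a point $0$ of the hypersurface,
\begin{equation}\label{eq-Saito}
\cJ_k(f^\beta)\text{ is the unit ideal at }0\iff\ta_0(f)>k+\beta.
\end{equation}
The second is \cite[Theorem~A$'$]{MP1}. If $f$ defines a reduced divisor $Z$ and $\alpha>0$ is rational, the Hodge ideals $I_k(\alpha Z)$ are given by
\begin{equation}\label{eq-MP}
V^\alpha_{\leq k}\big|_{s=-\alpha}=I_k(\alpha Z)\,f^{-k}\bs{f^{-\alpha}}.
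\end{equation}

\subsection{Logarithmic complexes}

Every point of $X$ has an affine neighborhood on which the following holds.

\begin{setup}\label{setup-log}
There are units $x_1,\dots,x_n\in R$ such that the forms $\dlog x_i$ are a basis of $\Omega^1_X$. We let $\vartheta_i=x_i\partial_i$ be the dual basis, and we put $\eta:=\dlog x_1\wedge\dots\wedge\dlog x_n$ and $x_0:=f$.

We fix a log resolution $\pi\colon Y\to X$ of $f$ that is a composition of blow-ups with smooth centers over $X\setminus U$. We let $D$ be the divisor of $f$ on $Y$, and we put $E=\sum_jE_j:=D_{\rm red}$ and
\[
G_\beta:=\lfloor\beta D\rfloor+E.
\]
Some effective divisor $H'$ supported on $E$ has $-H'$ ample, and $D$ is principal. By Serre vanishing, a large multiple $H$ of $H'+D$ satisfies
\begin{equation}\label{eq-Serre}
H^i\big(Y,\Omega^j_Y(\log E)(-H)\big)=0\quad\text{for all }i>0\text{ and all }j.
\end{equation}
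We fix such an $H$ and an integer $c\geq0$ with $E\leq H\leq cD+E$.
\end{setup}

Take variables $s_0,\dots,s_n$ and put $\theta:=\sum_{i=0}^ns_i\dlog x_i$. For an effective divisor $G=\sum_j e_jE_j$, consider the complex
\[
K(G):=\big(\Omega_Y^\bullet(\log E)(-G)[s_0,\dots,s_n],\ d+\theta\wedge\big),
\]
in degrees $0,\dots,n$. The $j$-forms of degree at most $k+j-n$ in the $s_i$ form a subcomplex $\Fil_kK(G)$. Note that $\Fil_{-1}K(G)=0$. On $n$-forms over $U$, define
\[
\epsilon(s_0^{a_0}\cdots s_n^{a_n}\,g\,\eta):=s^{a_0}(-\vartheta_1)^{a_1}\cdots(-\vartheta_n)^{a_n}(g\bs{f^s})\in M.
\]
The boundaries are spanned by the multiples, by monomials in the $s_i$, of the forms
\begin{equation}\label{eq-boundary}
\big(\vartheta_i(g)+s_0\,g\,\vartheta_i(f)/f+s_ig\big)\eta\qquad(1\leq i\leq n),
\end{equation}
and $\epsilon$ kills these. Since $U$ is affine, restriction to $U$ gives a map $\epsilon\colon H^n(Y,\Fil_kK(G))\to M$.

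Identifying $s_0$ with $s$, and $s_i$ with $\vartheta_i$ for $i\geq1$, we can write
\begin{equation}\label{eq-transfer}
K(G)=\Omega_Y^\bullet(\log E)(-G)[s]\bs{f^s}\otimes_{\cO_Y}\pi^*\cD_X.
\end{equation}
Right multiplication on $\cD_X$ makes $\Fil_kK(G)$ a complex of $R$-modules, and $\epsilon$ is $R$-linear.

The next statement is a form of Saito's direct image theorem. Closely related resolutions appear in \cite{CM}.

\begin{proposition}\label{prop-Saito}
For $\beta\in[0,1)$ and $k\geq0$, we have $H^j(Y,\Fil_kK(G_\beta))=0$ for $j\neq n$, and $\epsilon$ maps $H^n(Y,\Fil_kK(G_\beta))$ isomorphically onto $V^{>\beta}_{\leq k}$.
\end{proposition}

\begin{proof}
Let $V_Y^{>\beta}\sq M_Y:=\cO_Y(*E)[s]\bs{f^s}$ be the $V$-filtration on $Y$, filtered by degree in $s$. We quote two results. First,
\[
V_Y^{>\beta}=\cD_Y[s]\cdot\cO_Y(-\lfloor\beta D\rfloor)\bs{f^s};
\]
see \cite[Section~3]{Sa2} or \cite[Section~2]{BS}. Second, the filtered direct image $\pi_+V_Y^{>\beta}$ is strict, is concentrated in degree zero, and equals $V^{>\beta}$ with its filtration. This is \cite[Proposition~3.3.17 and Th\'eor\`eme~5.3.1]{Sa1} applied to $\pi\times{\rm id}_{\mathbb A^1}$. Indeed, the direct image of the graph module of $Y$ differs from the graph module of $X$ by summands supported on $X\times\{0\}$, and these have $V^{>0}=0$.

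Now filter the complex $\Omega_Y^\bullet(\log E)(-G_\beta)[s]\bs{f^s}\otimes\cD_Y$ as above, using the order of an operator plus its degree in $s$. Near a point of $E$, choose \'etale-local coordinates with $f=y_1^{a_1}\cdots y_l^{a_l}$ and all $a_i>0$. The associated graded complex is the Koszul complex over $\cO_Y[s,\xi_1,\dots,\xi_n]$ on
\[
y_i\xi_i+a_is\quad(i\leq l),\qquad\xi_i\quad(i>l).
\]
The zero locus of these elements has dimension $n+1$, and its part over $E$ has dimension $n$. Hence they form a regular sequence, and the Cohen--Macaulay quotient has no $f$-torsion. The quotient therefore embeds in its localization $\cO_Y(*E)[s]=\gr M_Y$. Over $U$ the same conclusions are immediate.

It follows that the complex is a filtered resolution of its image in $\omega_Y\otimes M_Y$, filtered by degree in $s$. By the first result this image is $\omega_Y\otimes V_Y^{>\beta}$. Its direct image is computed by replacing $\cD_Y$ with $\pi^*\cD_X$, which gives \eqref{eq-transfer}, shifted by $n$. The second result now gives the statement. The isomorphism is $\epsilon$ because this holds over $U$ and $M$ has no $f$-torsion.
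\end{proof}

\subsection{Reduction modulo $p^{m+1}$}

\begin{setup}\label{setup-red}
Fix $m\geq0$. Choose a finitely generated $\Z$-algebra $A\sq\C$ in which $m!$ is invertible, and a smooth model of $R$ over $A$ that contains $f$. Choose finitely generated models of the finitely many modules $V^{>\beta}_{\leq k}\sq\bigoplus_{j\leq k}R\delta_j$ with $k\leq m$ and $\beta\in[0,1)$, respecting the inclusions among them. We use the same letters for these models. By generic freeness we may assume that $R/f$ and the modules $(\bigoplus_{j\leq k}R\delta_j)/V^{>\beta}_{\leq k}$ are flat over $A$. Then $M/V^{>\beta}_{\leq k}$ is flat as well.

A \emph{reduction} is a homomorphism $A\to W:=W(\kappa)$, where $\kappa$ is a perfect field of characteristic $p>0$. We write $R_m$, $M_m$, $Y_m$ for the base changes to $W/p^{m+1}$. A submodule of $M$, or an ideal of $R$, is given the same name as the submodule or ideal that it generates after base change.
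\end{setup}

A statement holds \emph{for almost all reductions} if it holds for every reduction after $A$ is enlarged. In particular, we may always assume that $p$ exceeds a given bound. Reductions exist for every $A$, since $\Spec A$ has closed points at which it is smooth over $\Z$. If $R$ and $f$ are defined over $\Q$, all our choices can be made over $\Q$, and we can take $A=\Z[1/N]$ and $W=\Z_p$. This gives the formulations in the introduction.

\begin{lemma}\label{lem-spread}
In Setup~\ref{setup-log}, after enlarging $A$, the data have models for which $Y$ is smooth over $A$ and projective over $X$, the divisor $E$ has relative simple normal crossings, and the following hold over $A$.
\begin{enumerate}
\item The vanishing \eqref{eq-Serre} holds, and $H^0(Y,\Omega_Y^n)=R\eta$.
\item We have $H^j(Y,\Fil_kK(G_\beta))=0$ for all $j>n$, $k\geq0$, and $\beta\in[0,1)$.
\item We have $\epsilon\big(H^n(Y,\Fil_kK(G_\beta))\big)=V^{>\beta}_{\leq k}$ for all $k\leq m$ and $\beta\in[0,1)$.
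\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) concerns finitely many coherent sheaves and holds over $\C$. For the other parts, note that there are only finitely many divisors $G_\beta$.

The differential of $\gr K(G_\beta)$ is $\theta\wedge$, which is linear. The cohomology of this complex is therefore finitely generated over $R[s_0,\dots,s_n]$. Over $\C$ it vanishes in degrees greater than $n$ by Proposition~\ref{prop-Saito}, so the same holds over a localization of $A$. Part (ii) follows by induction on $k$.

The description \eqref{eq-transfer} is valid over $A$ if $\cD_X$ denotes the ring $\bigoplus_aR\vartheta^a$. Since the graded pieces of $\Fil_kK(G_\beta)$ are coherent, the left side of (iii) is a finitely generated $R$-submodule of $M$. The two sides agree over $\C$, and hence over a localization of $A$.
\end{proof}

\section{Definition and characterization of the modules $T_m(f,r)$}

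We fix $m$ and a reduction as in Setup~\ref{setup-red}. Lifts of Frobenius are understood to extend the Frobenius of $W$. Such a lift $F\colon R_m\to R_m$ exists by smoothness, and $F_*R_m$ is finitely generated projective \cite[Section~2.2]{BQ}.

\subsection{The module $R_m[f^{-1},s]\bs{f^{ps}}$}

Let $M'_m:=R_m[f^{-1},s]\bs{f^{ps}}$, where a derivation $\partial$ acts by $\partial\bs{f^{ps}}=ps\,\partial(f)f^{-1}\bs{f^{ps}}$. For $w\in pR_m[f^{-1}]$, put $(1+w)^s:=\sum_{j\leq m}\binom sjw^j$. This obeys the usual rules for products and derivatives, because $p>m$ and $p^{m+1}=0$. We extend $F$ to a map
\[
F\colon M_m\longrightarrow M'_m,\qquad F(gs^j\bs{f^s}):=F(g)\,s^j\big(F(f)/f^p\big)^s\bs{f^{ps}}.
\]
It induces an isomorphism $F^*M_m\cong M'_m$. Hence every $\phi\in\Hom_{R_m}(F_*R_m,R_m)$ extends to a map $\phi\colon M'_m\to M_m$ with $\phi(gF(u))=\phi(g)u$. Expanding $(f^p/F(f))^s$ gives $\bs{f^{ps}}=\sum_j(F(f)-f^p)^jF(\delta_j)$, and therefore
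\begin{equation}\label{eq-generators}
\phi(f^r\bs{f^{ps}})=\sum_{j=0}^m\phi\big(f^r(F(f)-f^p)^j\big)\,\delta_j.
\end{equation}
At an integer $s=a$, this specializes to $\phi(f^{pa+r})$.

\begin{definition}
An $R_m$-submodule of $M_m$ is \emph{admissible} if it is stable under $ps$ and under $p\partial$ for every $W$-linear derivation $\partial$ of $R_m$. For $0\leq r<p$, we let $T_m(f,r)$ be the smallest admissible submodule that contains $\phi(f^r\bs{f^{ps}})$ for every $\phi\in\Hom_{R_m}(F_*R_m,R_m)$.
\end{definition}

\begin{lemma}\label{lem-indep}
The module $T_m(f,r)$ commutes with localization and does not depend on $F$.
\end{lemma}

\begin{proof}
The first claim holds because $\Hom_{R_m}(F_*R_m,R_m)$ commutes with localization, and because localizations and preimages of admissible submodules are admissible. We may thus assume that $R_m$ has \'etale coordinates $x_1,\dots,x_n$.

Let $N$ be admissible. Since $F_*R_m$ is finitely generated projective, $N$ contains $T_m(f,r)$ if and only if $f^r\bs{f^{ps}}\in R_m\cdot F(N)$. If $F'$ is another lift, we claim that
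\[
F'(u)=\sum_{|a|\leq m}\frac{(F'(x)-F(x))^a}{a!}\,F(\partial^au)\qquad(u\in M_m).
\]
It suffices to check this for $u=g\bs{f^s}$ with $g\in R_m[f^{-1}]$. Both sides then have degree at most $m$ in $s$. They agree at $s=0,\dots,m$ by Taylor's formula, so they are equal because $p>m$. The coefficient of $F(\partial^au)$ is divisible by $p^{|a|}$, so $F'(N)\sq R_m\cdot F(N)$. By symmetry, $R_m\cdot F(N)$ does not depend on $F$.
\end{proof}

\subsection{A description by differential forms}

In this subsection and the next, we work in the situation of Lemma~\ref{lem-spread}, we take the lift with $F(x_i)=x_i^p$ for $1\leq i\leq n$, and we assume that
\begin{equation}\label{eq-p-large}
p>(m+n+1)(m+1).
\end{equation}
The monomials $x_1^{a_1}\cdots x_n^{a_n}$ with $0\leq a_i<p$ are a basis of $F_*R_m$. Let $\psi$ be the projection onto the basis element $1$. Every $\phi$ has the form $\psi(g\,\cdot)$ for some $g\in R_m$. The identity $\vartheta_i(x^aF(u))=x^aF(a_iu+p\vartheta_iu)$ shows that
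\begin{equation}\label{eq-psi}
\psi\circ\vartheta_i=p\vartheta_i\circ\psi\quad\text{on }M'_m.
\end{equation}

Let $B:=(W/p^{m+1})[s_0,\dots,s_n]/(s_0,\dots,s_n)^{m+1}$. We make $M_m$ a $B$-module by letting $s_0$ act as $ps$, and $s_i$ as $-p\vartheta_i$ for $i\geq1$. For $z\in\{1,p\}$, consider the complex on $Y_m$ given by
\[
K_z(G):=\big(\Omega_Y^\bullet(\log E)(-G)\otimes_AB,\ \nabla_z:=z\,d+\theta\wedge\big).
\]
On $n$-forms over $U$, define additive maps to $M_m$, commuting with the $s_i$, by
\[
\epsilon_p(g\eta):=g\bs{f^s},\qquad\epsilon_1(g\eta):=\psi(g\bs{f^{ps}})\qquad(g\in R_m[f^{-1}]).
\]
The map $\epsilon_p$ kills the image of $\nabla_p$, by the same computation as for $\epsilon$. The map $\epsilon_1$ kills the forms \eqref{eq-boundary} by \eqref{eq-psi}. We thus obtain maps $\epsilon_z\colon H^n(Y_m,K_z(G))\to M_m$, compatible with the inclusions obtained by varying $G$. Put
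\[
N_m(\beta):=\sum_{k=0}^mp^kV^{>\beta}_{\leq k}\sq M_m.
\]

\begin{lemma}\label{lem-two-sides}
For $0\leq r<p$ and $\beta\in[0,1)$, we have
\[
T_m(f,r)=\epsilon_1(f^rR\eta\otimes_AB)\qquad\text{and}\qquad N_m(\beta)=\epsilon_p\big(H^n(Y_m,K_p(G_\beta))\big).
\]
\end{lemma}

\begin{proof}
The set $\epsilon_1(f^rR\eta\otimes_AB)$ is the $B$-span of the $R_m$-module $\psi(R_mf^r\bs{f^{ps}})$. This span is again an $R_m$-module, since $[p\vartheta_i,g]=p\vartheta_i(g)$. The first equality follows.

For the second, let $z$ be a variable, and let $\mathcal K$ be the complex $\Omega_Y^\bullet(\log E)(-G_\beta)[z,s_0,\dots,s_n]$ with differential $z\,d+\theta\wedge$. The $j$-forms that are homogeneous of degree $k+j-n$ in $z,s_0,\dots,s_n$ form a direct summand, which is identified with $\Fil_kK(G_\beta)$ by setting $z=1$. Thus $\mathcal K\cong\bigoplus_k\Fil_kK(G_\beta)$.

The \v{C}ech complex of $\mathcal K$ for a finite affine cover is a bounded complex of flat $A[z,s_0,\dots,s_n]$-modules. It is exact in degrees greater than $n$ by Lemma~\ref{lem-spread}(ii), so its $n$-th cohomology commutes with base change. Setting $z=p$ gives
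\[
H^n(Y_m,K_p(G_\beta))=H^n(Y,\mathcal K)\otimes_{A[z,s_0,\dots,s_n]}B.
\]
This group is spanned over $W$ by the images of the classes $\xi\in H^n(Y,\Fil_kK(G_\beta))$ with $k\geq0$. The map $\epsilon_p$ sends the image of such a class to $p^k\epsilon(\xi)$. We conclude by Lemma~\ref{lem-spread}(iii).
\end{proof}

\subsection{The divided Frobenius}

The next proposition connects the two descriptions in Lemma~\ref{lem-two-sides}. Frobenius need not lift to $Y$. We therefore interpolate between local lifts and integrate over the interpolation parameters.

\begin{proposition}\label{prop-DI}
Let $G'$ be an effective integral combination of the $E_j$, and let $G:=\lceil G'/p\rceil$. There is an isomorphism of groups
\[
\Phi\colon H^n(Y_m,K_p(G))\longrightarrow H^n(Y_m,K_1(G'))
\]
with $\epsilon_1\circ\Phi=\epsilon_p$.
\end{proposition}

\begin{proof}
Cover $Y$ by a finite ordered family of affine charts $Y^a$. We require each chart to have \'etale coordinates $y_1,\dots,y_n$ that consist of equations for the $E_j$ meeting it, together with units. One of the charts is $U$, with coordinates $x_1,\dots,x_n$. We base change to $W$ and complete $p$-adically.

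Below, $S$ is the ring of an affine open subset of an intersection of charts. It has no $p$-torsion, and all constructions will commute with shrinking the subset. A \emph{monomial} is an element of $S$ that is a unit times a product of equations of the $E_j$. The elements $x_0,\dots,x_n$ are monomials, and so are the coordinates of any chart containing the subset.

\smallskip
\emph{Step 1: families of lifts.}
Let $S\langle t\rangle$ be the $p$-adic completion of $S[t_1,\dots,t_q]$. Consider the closed subring
\[
S_q:=\Big\{\sum_\nu b_\nu t^\nu\ \Big|\ b_\nu\in p^{\max_i\nu_i}S\Big\}
\]
and its ideal $P_q:=S_q\cap pS\langle t\rangle$, with $S_0:=S$. We have $S_q/P_q=S/p$. A \emph{family of lifts} is a homomorphism $\varphi\colon S\to S_q$ that extends the Frobenius of $W$, induces the Frobenius of $S/p$, and satisfies $\varphi(u)\in u^p(1+P_q)$ for every monomial $u$.

Given a chart and elements $w_1,\dots,w_n\in P_q$, there is a unique family with $\varphi(y_i)=y_i^p(1+w_i)$. Indeed, \'etaleness gives a unique such homomorphism because $P_q$ is topologically nilpotent, and the condition on monomials is automatic for units.

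For $I=(a_0<\dots<a_q)$, we define a family $\varphi_I(t_1,\dots,t_q)$ on $Y^{a_0}\cap\dots\cap Y^{a_q}$ by induction on $q$. Let the $y_i$ be the coordinates of $Y^{a_0}$. If $q=0$, put $\varphi_I(y_i):=y_i^p$. If $q>0$, write $\varphi_{(a_1,\dots,a_q)}(t_2,\dots,t_q)(y_i)=y_i^p(1+w_i)$, and put
\[
\varphi_I(y_i):=y_i^p(1+t_1w_i).
\]
Uniqueness and induction give, for $1\leq i\leq q$,
\begin{equation}\label{eq-faces}
\varphi_I|_{t_i=1}=\varphi_{I\setminus a_{i-1}},\qquad\varphi_I|_{t_i=0}=\varphi_{(a_0,\dots,a_{i-1})}(t_1,\dots,t_{i-1}).
\end{equation}

\smallskip
\emph{Step 2: the map attached to a family.}
For a family $\varphi$ and a monomial $u$, put
\[
\lambda(u):=p^{-1}\log\big(\varphi(u)/u^p\big)\in S\langle t\rangle.
\]
We use continuous logarithmic forms on $S\langle t\rangle$, including the $dt_i$. We have $\varphi^*\dlog u=p(\dlog u+d\lambda(u))$. Hence the map $\zeta$ given by $p^{-j}\varphi^*$ on logarithmic $j$-forms is well defined and multiplicative, and $d\circ\zeta=\zeta\circ p\,d$. It sends forms with coefficients in $\cO(-G)$ to forms with coefficients in $\cO(-pG)\sq\cO(-G')$.

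Extend scalars to $B$, letting $\zeta$ fix the $s_i$, and put $\Lambda:=\sum_{i=0}^ns_i\lambda(x_i)$. Then $\zeta(\theta)=\theta+d\Lambda$. Define
\[
\Phi_\varphi(\omega):=e^\Lambda\zeta(\omega),\qquad e^\Lambda:=\sum_{j\leq m}\Lambda^j/j!.
\]
Since $\Lambda^md\Lambda=0$, we have $de^\Lambda=e^\Lambda d\Lambda$, and therefore
\begin{equation}\label{eq-chain}
(d+\theta\wedge)\,\Phi_\varphi(\omega)=\Phi_\varphi(\nabla_p\omega).
\end{equation}

We next bound degrees in each variable $t_i$. An element of $S_q$ has degree at most $l$ modulo $p^{l+1}$. Let $w\in P_q$. For $j\geq p$, the term $w^j/j$ is divisible by $p^{p-1}$, and hence by $p^{m+2}$. Thus $\log(1+w)$ is congruent to an element of $S_q$ modulo $p^{m+2}$. It follows that $\lambda(u)$ has degree at most $m+1$ modulo $p^{m+1}$. If the monomial $u$ generates $\cO(-G)$ and $g\in S$, then
\[
\Phi_\varphi\Big(ug\bigwedge_{i\in J}\dlog y_i\Big)=u^p\cdot\frac{\varphi(ug)}{u^p}\cdot e^\Lambda\bigwedge_{i\in J}\big(\dlog y_i+d\lambda(y_i)\big),
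\]
with $\varphi(ug)/u^p\in S_q$. The coefficients of $\Phi_\varphi(\omega)$ thus have degree at most $m+(m+n)(m+1)$ in each $t_i$. By \eqref{eq-p-large}, this is at most $p-2$.

\smallskip
\emph{Step 3: gluing.}
On polynomials of degree at most $p-2$, the rule $\int_0^1t^j\,dt=1/(j+1)$ is defined, and the fundamental theorem of calculus holds. Put
\[
h_I(\omega):=\int_{[0,1]^q}\Phi_{\varphi_I}(\omega),
\]
where we integrate the coefficient of $dt_1\wedge\dots\wedge dt_q$, written on the left. We integrate \eqref{eq-chain} and apply Stokes' formula. By \eqref{eq-faces}, the face $t_i=1$ contributes $(-1)^{i-1}h_{I\setminus a_{i-1}}(\omega)$, and the face $t_q=0$ contributes $(-1)^qh_{I\setminus a_q}(\omega)$. A face $t_i=0$ with $i<q$ contributes nothing, because the family there does not depend on $t_q$. We get
\[
h_I(\nabla_p\omega)=\sum_{i=0}^q(-1)^ih_{I\setminus a_i}(\omega)+(-1)^q\nabla_1h_I(\omega),
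\]
where the sum is absent if $q=0$.

Thus $\omega\mapsto(h_I(\omega))_I$ is a morphism from $K_p(G)$ to the \v{C}ech resolution of $K_1(G')$. It defines a morphism $\Phi\colon K_p(G)\to K_1(G')$ in the derived category of abelian sheaves on $Y_m$. Over $Y^a$, projection onto the component $I=(a)$ is a left inverse of the augmentation of the \v{C}ech resolution. Hence $\Phi$ restricts on $Y^a$ to $\Phi_{\varphi_a}$.

\smallskip
\emph{Step 4: the morphism $\Phi$ is an isomorphism.}
We check that $\Phi_{\varphi_a}$ is a quasi-isomorphism. Both complexes are flat over the artinian local ring $B$, and the map is semilinear for an automorphism of $B$. Filtering by powers of the maximal ideal, we may therefore work modulo that ideal. The source then has zero differential, the target has differential $d$, and the map is
\[
g\bigwedge_{i\in J}\dlog y_i\longmapsto g^p\bigwedge_{i\in J}\dlog y_i.
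\]
Let $y^b$ generate $\cO(-G')$, with $b_i=0$ whenever $y_i$ is a unit coordinate. The target is the direct sum of the subcomplexes
\[
y^e\,\cO^p\otimes{\textstyle\bigwedge^\bullet}\langle\dlog y_1,\dots,\dlog y_n\rangle\qquad(b_i\leq e_i<b_i+p).
\]
The differential on such a summand is the wedge product with $\sum_ie_i\dlog y_i$. The summand is thus exact unless $p$ divides every $e_i$. The remaining summand has $e_i=p\lceil b_i/p\rceil$, and the source maps isomorphically onto it.

\smallskip
\emph{Step 5: restriction to $U$.}
On this chart we have $\varphi_a=F$ and $\Lambda=s_0\lambda(f)$. Since $s_0$ acts on $M_m$ as $ps$ and $e^{ps\lambda(f)}=(F(f)/f^p)^s$, we obtain
\[
\epsilon_1(\Phi(g\eta))=\psi\big(e^{ps\lambda(f)}F(g)\bs{f^{ps}}\big)=\psi(F(g\bs{f^s}))=g\bs{f^s}=\epsilon_p(g\eta).
\]
All these maps commute with the $s_i$, so $\epsilon_1\circ\Phi=\epsilon_p$.
\end{proof}

\subsection{Comparison with the $V$-filtration}

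We now drop the assumption that $R$ has global coordinates.

\begin{theorem}\label{thm-main}
Let $R$ be a smooth $\C$-domain, and let $f\in R$ be nonzero. There is an integer $c\geq0$ such that, for every $m\geq0$, the following hold for almost all reductions:
\begin{align*}
T_m(f,r)&\sq\sum_{k=0}^mp^kV^{>r/p}_{\leq k}&&\text{for all }0\leq r<p,\\
T_m(f,r)&\supseteq\sum_{k=0}^mp^kV^{>(r+c)/p}_{\leq k}&&\text{for all }0\leq r<p-c.
\end{align*}
\end{theorem}

\begin{proof}
Cover $X$ by finitely many open sets as in Setup~\ref{setup-log}, and let $c$ be the largest of their constants. By Lemma~\ref{lem-indep}, we may work on one of these sets and use the lift $F(x_i)=x_i^p$. Enlarge $A$ so that Lemma~\ref{lem-spread} and \eqref{eq-p-large} hold.

We have $\lceil(rD+E)/p\rceil=G_{r/p}$. Lemma~\ref{lem-two-sides} and Proposition~\ref{prop-DI} therefore give
\begin{equation}\label{eq-key}
N_m(r/p)=\epsilon_1\big(H^n(Y_m,K_1(rD+E))\big)\qquad(0\leq r<p).
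\end{equation}
The last term of $K_1(rD+E)$ is $f^r\Omega^n_Y\otimes_AB$. Every element of $f^rR\eta\otimes_AB$ is a global section of this term, and so defines a class in $H^n$. By Lemma~\ref{lem-two-sides}, this gives $T_m(f,r)\sq N_m(r/p)$.

Now suppose that $r+c<p$. Since $(r+c)D+E\geq rD+H$, applying \eqref{eq-key} to $r+c$ gives
\[
N_m((r+c)/p)\sq\epsilon_1\big(H^n(Y_m,K_1(rD+H))\big).
\]
The sheaves $\Omega_Y^j(\log E)(-rD-H)$ are flat over $A$. They have no higher cohomology, by \eqref{eq-Serre} and because $D$ is principal. Hence they remain acyclic after base change to $B$, and their global sections commute with that base change. Every class in $H^n(Y_m,K_1(rD+H))$ is thus represented by an element of
\[
f^rH^0\big(Y,\Omega_Y^n(E-H)\big)\otimes_AB.
\]
As $H\geq E$, this module maps into $f^rR\eta\otimes_AB$. By Lemma~\ref{lem-two-sides}, we conclude that $N_m((r+c)/p)\sq T_m(f,r)$.
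\end{proof}

From now on, $c$ denotes the constant in Theorem~\ref{thm-main}.

\begin{corollary}\label{cor-main}
Fix $m\geq0$ and $\beta\in[0,1)$. For almost all reductions, we have
\[
T_m(f,\lceil\beta p\rceil)=\sum_{k=0}^mp^kV^{>\beta}_{\leq k}\qquad\text{and}\qquad T_m(f,\lceil\beta p\rceil)\cap p^mM_m=p^mV^{>\beta}_{\leq m}.
\]
\end{corollary}

\begin{proof}
For large $p$, the module $V^{>\gamma}$ is constant for $\beta\leq\gamma\leq\beta+(c+1)/p$. This gives the first equality, and shows that $T_m(f,\lceil\beta p\rceil)$ lies between $p^mV^{>\beta}_{\leq m}$ and $V^{>\beta}_{\leq m}$. Since $M_m/V^{>\beta}_{\leq m}$ is flat over $W/p^{m+1}$, we have $V^{>\beta}_{\leq m}\cap p^mM_m=p^mV^{>\beta}_{\leq m}$.
\end{proof}

Under the isomorphism $p^mM_m\cong M_0$, the second equality recovers the mod-$p$ reduction of $V^{>\beta}_{\leq m}$.

\section{Consequences for invariants of singularities}

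\subsection{Hodge ideals and higher multiplier ideals}

\begin{corollary}\label{cor-Hodge}
Suppose that $f$ defines a reduced divisor $Z$. Fix $m\geq0$ and a rational number $\alpha\in(0,1]$. For almost all reductions, we have
\[
T_m(f,\lceil\alpha p\rceil-c-1)\big|_{s=-\alpha}=\sum_{k=0}^mp^kI_k(\alpha Z)f^{-k}\bs{f^{-\alpha}}.
\]
The intersection of this module with $p^mR_m[f^{-1}]\bs{f^{-\alpha}}$ is $p^mI_m(\alpha Z)f^{-m}\bs{f^{-\alpha}}$.
\end{corollary}

\begin{proof}
For $r=\lceil\alpha p\rceil-c-1$ and $p$ large, we have $V^{>r/p}=V^{>(r+c)/p}=V^\alpha$. The first statement follows from Theorem~\ref{thm-main} and \eqref{eq-MP}. For the second, enlarge $A$ so that $R/I_m(\alpha Z)$ is flat, and argue as in Corollary~\ref{cor-main}.
\end{proof}

For an ideal $\fa\sq R_0$, let $\cC(\fa)$ be the ideal generated by the $\phi(\fa)$ with $\phi\in\Hom_{R_0}(F_*R_0,R_0)$. Recall that $\cC(\fa)\sq\fb$ if and only if $\fa\sq\fb^{[p]}$, and that $\cC(\fb^{[p]}\fa)=\fb\,\cC(\fa)$; see \cite{BMS}.

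Let $J\sq R_0$ be the ideal generated by $f$ and by the $\partial(f)$ for all derivations $\partial$. A lift of Frobenius on $R_1$ defines an element $\Delta(f):=(F(f)-f^p)/p\in R_0$. By Taylor's formula, a different lift changes $\Delta(f)$ by an element of $J^{[p]}$. Hence the ideal
\[
\Jac_p(f):=(\Delta(f))+J^{[p]}\sq R_0
\]
does not depend on the lift.

\begin{theorem}\label{thm-higher}
Fix $k\geq0$. For almost all reductions, we have
\[
\cJ_k(f^{(r+c)/p})\sq\cC\big(f^r\Jac_p(f)^k\big)\sq\cJ_k(f^{r/p})
\]
in $R_0$, where the first inclusion holds for $0\leq r<p-c$ and the second for $0\leq r<p$. In particular, for fixed $\beta\in[0,1)$ and almost all reductions,
\[
\cJ_k(f^\beta)=\cC\big(f^{\lceil\beta p\rceil}\Jac_p(f)^k\big).
\]
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm-main} with $m=k$. All the modules there lie in $\bigoplus_{j\leq k}R_k[f^{-1}](ps)^j\bs{f^s}$. On this module we have a well-defined symbol map
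\[
\sum_jg_j(ps)^j\bs{f^s}\longmapsto\sum_j(g_j\bmod p)(-f\tau)^j\in R_0[f^{-1}][\tau]/(\tau^{k+1}).
\]
It sends $p^j\delta_j$ to $\tau^j/j!$. It turns $ps$ and $p\partial$ into multiplication by $-f\tau$ and $-\partial(f)\tau$, respectively.

The symbol of $p^l\sum_{j\leq l}v_j\delta_j$ is $v_l\tau^l/l!$. So the coefficients of $\tau^k$ in the symbols of $\sum_{l\leq k}p^lV^{>\beta}_{\leq l}$ form the ideal $\cJ_k(f^\beta)$.

By \eqref{eq-generators}, the symbols of $T_k(f,r)$ form the $R_0[J\tau]$-module generated by the elements
\[
\sum_{j\leq k}\phi\big(f^r\Delta(f)^j\big)\tau^j/j!.
\]
Here $\phi$ runs over all of $\Hom_{R_0}(F_*R_0,R_0)$, since every such map lifts to $R_k$ by projectivity. The coefficients of $\tau^k$ in this module form the ideal
\[
\sum_{j=0}^kJ^{k-j}\,\cC\big(f^r\Delta(f)^j\big)=\cC\big(f^r\Jac_p(f)^k\big).
\]
The inclusions now follow from Theorem~\ref{thm-main}.
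\end{proof}

\subsection{The minimal exponent and $\nu$-invariants}

In this subsection $R=\C[x_1,\dots,x_n]$ and $0\neq f\in\fn^2$. We write $\fn$ for the ideal $(x_1,\dots,x_n)$ over any base, and we put $\ta:=\ta_0(f)$. Recall that $\ta$ is rational and $0<\ta\leq n/2$ \cite[Theorem~E]{MP1}.

Given a reduction, we use the lift $F(x_i)=x_i^p$ on $W[x]$, and we put $\Delta:=(F(f)-f^p)/p$. Let
\[
\Gamma:=\bigoplus_{u\in\mathbb N^n}W\,\frac{x^u}{u!}\sq W[1/p][x]
\]
be the divided power algebra. It is stable under the $\partial_i$, and it contains $g^a/a!$ for all $g\in\fn W[x]$. An element lies in $p\Gamma$ exactly when all of its partial derivatives at the origin lie in $pW$. In particular, $W[x]\cap p\Gamma=(p,x_1^p,\dots,x_n^p)$, so $R_0/\fn^{[p]}$ is a subring of $\Gamma/p\Gamma$.

\begin{definition}
We set $\tn_f(p):=\max\{a\geq0\mid f^a/a!\notin p\Gamma\}$.
\end{definition}

The notation suppresses the dependence on the reduction. The maximum exists by the next lemma.

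\begin{lemma}\label{lem-PD}\leavevmode
\begin{enumerate}
\item If $f\in\fa\fb$ for ideals $\fa,\fb\sq\fn W[x]$, then $f^a/a!\in(\fa\fb)^a+p\Gamma$ for all $a$. In particular, $\tn_f(p)\leq n(p-1)/2$.
\item If $a=kp+r$ with $0\leq k,r<p$, then $f^a/a!\notin p\Gamma$ if and only if $f^r\Delta^k\notin\fn^{[p]}$ in $R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $f=\sum_ig_ih_i$ with $g_i\in\fa$ and $h_i\in\fb$. Then
\[
\frac{f^a}{a!}=\sum_{\sum a_i=a}\ \prod_i\frac{(g_ih_i)^{a_i}}{a_i!},\qquad\frac{(g_ih_i)^{a_i}}{a_i!}=a_i!\cdot\frac{g_i^{a_i}}{a_i!}\cdot\frac{h_i^{a_i}}{a_i!}.
\]
The terms with some $a_i\geq p$ lie in $p\Gamma$, and the others lie in $(\fa\fb)^a$. Taking $\fa=\fb=\fn$ gives the bound.

For (ii), note that $x_i^p\in p\Gamma$, and hence $F(f)\in p^2\Gamma$. Thus $f^p/p\equiv-\Delta$ modulo $p\Gamma$. The statement follows because $a!$ is $p^k$ times a unit.
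\end{proof}

\begin{theorem}\label{thm-minexp}
For almost all reductions, the following hold.
\begin{enumerate}
\item The number $\tn_f(p)-p\,\ta$ is a root of $b_{f,0}(s)/(s+1)$. In particular, $\tn_f(p)\leq(p-1)\ta$, and $\tn_f(p)/p$ tends to $\ta$ as $p\to\infty$.
\item If $m=\lceil\ta\rceil-1$, then $\tn_f(p)=\max\{a\mid f^a\notin(x_1^p,\dots,x_n^p)R_m\}$.
\item For $1\leq k\leq n$, we have $\ta>k$ if and only if $\Delta^k\notin\fn^{[p]}$ in $R_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $J\sq\fn$, the ideal $\cC(f^r\Jac_p(f)^k)$ is contained in $\fn$ if and only if $f^r\Delta^k\in\fn^{[p]}$. Enlarge $A$ so that each of the finitely many ideals $\cJ_k(f^\beta)$ with $k\leq n$ either lies in $\fn$ or contains an element with constant term $1$. Theorem~\ref{thm-higher} and \eqref{eq-Saito} then give, for $0\leq k\leq n$ and $0\leq r<p$,
\begin{align}
f^r\Delta^k\notin\fn^{[p]}\quad&\Longrightarrow\quad k+r/p<\ta,\label{eq-up}\\
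r+c<p\ \text{ and }\ k+(r+c)/p<\ta\quad&\Longrightarrow\quad f^r\Delta^k\notin\fn^{[p]}.\label{eq-down}
\end{align}
Taking $r=0$ and $p$ large proves (iii).

Put $a:=\tn_f(p)$. Lemma~\ref{lem-PD} and \eqref{eq-up} give $a<p\,\ta$. Write $\ta=m+\alpha$ with $m\in\Z$ and $\alpha\in(0,1]$, and apply \eqref{eq-down} with $k=m$ and $r=\lceil\alpha p\rceil-c-1$. We obtain
\begin{equation}\label{eq-bounds}
p\,\ta-c-1\leq a<p\,\ta.
\end{equation}
In particular, $mp\leq a<(m+1)p$ for large $p$. The ring $R_m/(x_1^p,\dots,x_n^p)$ is free over $W/p^{m+1}$, and in it we have $f^p=-p\Delta$. Hence $f^{mp+r}=(-p)^mf^r\Delta^m$ and $f^{(m+1)p}=0$ in this ring. Part (ii) now follows from Lemma~\ref{lem-PD}(ii).

For (i), put $\widetilde b(s):=b_{f,0}(s)/(s+1)\in\Q[s]$. We adapt the specialization argument of \cite{MTW}. After enlarging $A$, there is an equation
\[
h\,(s+1)\,\widetilde b(s)f^s=P(s)f^{s+1},
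\]
where $h\in A[x]$ has $h(0)=1$ and $P(s)\in A[s]\langle x_i,\partial_i\rangle$. Setting $s=a$ and dividing by $(a+1)!$ gives
\[
h\,\widetilde b(a)\,\frac{f^a}{a!}=P(a)\,\frac{f^{a+1}}{(a+1)!}\in p\Gamma.
\]
In $\Gamma/p\Gamma$, the element $h$ is a unit and $f^a/a!$ is nonzero. Hence $\widetilde b(a)\equiv0\pmod p$.

Let $\rho:=a-p\,\ta$. For large $p$ we have $\rho\equiv a$ in $\Z_{(p)}/p$, so $\widetilde b(\rho)\in p\Z_{(p)}$. The denominator of $\rho$ divides that of $\ta$. By \eqref{eq-bounds}, $\rho$ therefore lies in a finite set that does not depend on the reduction. For large $p$ this forces $\widetilde b(\rho)=0$, and then $\rho\leq-\ta$.
\end{proof}

\begin{remark}
The integer in (ii) is the invariant $\nu^\fn_f(F,p)$ of \cite[Section~3.5]{BQ}. There is no conflict with the description of the negative Bernstein--Sato roots in \cite{BQ}. Those roots are $p$-adic limits of $\nu$-invariants of level $e\to\infty$, whereas here $e=1$.

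For a reduced hypersurface, the condition $\ta>k$ is equivalent to having $(k-1)$-rational singularities at the origin \cite{FL,MP2}. Part (iii) is thus a Fedder-type criterion for that property.
\end{remark}

\begin{example}
Let $f=x_1^{d_1}+\dots+x_n^{d_n}$ with $2\leq d_i<p$. The multinomial theorem gives $\tn_f(p)=\sum_i\lfloor(p-1)/d_i\rfloor$. If $u_i$ is the remainder of $p$ modulo $d_i$, this reads
\[
\tn_f(p)=p\sum_i\frac1{d_i}-\sum_i\frac{u_i}{d_i}.
\]
We recover the minimal exponent $\sum_i1/d_i$ and the root $-\sum_iu_i/d_i$. For the quadric, $\tn_f(p)=n(p-1)/2$ and the root is $-n/2$.
\end{example}

\subsection{Subadditivity and upper bounds in characteristic zero}

\begin{theorem}\label{thm-subadd}
Let $R$ be a smooth $\C$-domain, and let $f\in R$ be nonzero. For integers $k,l\geq0$ and real numbers $\beta,\gamma\geq0$ with $\beta+\gamma<1$, we have
\[
\cJ_{k+l}(f^{\beta+\gamma})\sq\cJ_k(f^\beta)\cdot\cJ_l(f^\gamma).
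\]
\end{theorem}

\begin{proof}
By generic freeness, it suffices to prove the inclusion in $R_0$ for almost all reductions. Put $\fa:=f^{\lceil\beta p\rceil}\Jac_p(f)^k$ and $\fb:=f^{\lceil\gamma p\rceil}\Jac_p(f)^l$. The exponent of $f$ in $\fa\fb$ lies between $(\beta+\gamma)p$ and $(\beta+\gamma)p+2$. By Theorem~\ref{thm-higher}, the three ideals in the statement therefore reduce to $\cC(\fa\fb)$, $\cC(\fa)$, and $\cC(\fb)$. Since $\fa\fb\sq(\cC(\fa)\,\cC(\fb))^{[p]}$, we have $\cC(\fa\fb)\sq\cC(\fa)\,\cC(\fb)$.
\end{proof}

\begin{theorem}\label{thm-upper}
Let $R=\C[x_1,\dots,x_n]$, and let $0\neq f\in\fn^2$.
\begin{enumerate}
\item We have $\ta_0(f)\leq\lct_0(x_1\partial_1f,\dots,x_n\partial_nf)\leq\lct_0\big(\fn\cdot(\partial_1f,\dots,\partial_nf)\big)$.
\item If $f\in\fa\fb$ for ideals $\fa,\fb\sq\fn$, then $\ta_0(f)\leq\lct_0(\fa\fb)$.
\end{enumerate}
\end{theorem}

\begin{proof}
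Put $I:=(f,x_1\partial_1f,\dots,x_n\partial_nf)$ in case (i), and $I:=\fa\fb$ in case (ii). Choose a common log resolution $\mu\colon Y'\to X$ of $I$ and $x_1\cdots x_nf$. Write $I\cO_{Y'}=\cO_{Y'}(-L)$, and spread these data out over $A$. Take a reduction as in Theorem~\ref{thm-minexp}, and put $a:=\tn_f(p)$.

We claim that some $g\in R_0\setminus\fn^{[p]}$ is a section of $\cO_{Y'_0}(-aL)$. In case (ii), this follows from Lemma~\ref{lem-PD}(i). In case (i), write $a=kp+r$ with $0\leq r<p$, and take $g:=f^r\Delta^k$. By Lemma~\ref{lem-PD}(ii), we have $g\notin\fn^{[p]}$. It remains to show that $\Delta$ is a section of $\cO_{Y'_0}(-pL)$.

On a chart of the $p$-adic completion of $Y'$, choose coordinates in which $f$ and the $x_i$ are units times monomials. Let $\varphi$ be the lift of Frobenius that raises these coordinates to the $p$-th power. There are regular functions $w_0,\dots,w_n$ with $\varphi(f)=f^p(1+pw_0)$ and $\varphi(x_i)=x_i^p(1+pw_i)$ for $i\geq1$. Substituting the latter into the polynomial $f$ gives
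\[
\varphi(f)\equiv F(f)+p\sum_{i=1}^nw_i\,(x_i\partial_if)^p\pmod{p^2}.
\]
Comparing the two expressions for $\varphi(f)$, we get
\[
\Delta\equiv w_0f^p-\sum_{i=1}^nw_i\,(x_i\partial_if)^p\pmod p.
\]
This proves the claim.

The trace of Frobenius on $Y'_0$ is compatible with the one on $X_0$, and it maps $F_*(\omega_{Y'_0}(-aL))$ into $\omega_{Y'_0}(-\lfloor aL/p\rfloor)$. Therefore
\[
\cC(g)\sq\mu_*\cO_{Y'_0}\big(K_{Y'/X}-\lfloor aL/p\rfloor\big).
\]
Since $\cC(g)\not\sq\fn$, the divisor $K_{Y'/X}-\lfloor aL/p\rfloor$ is effective over a neighborhood of the origin. This says that $a/p<\lct_0(I)$. Letting $p\to\infty$ and using Theorem~\ref{thm-minexp}, we obtain $\ta_0(f)\leq\lct_0(I)$, which proves (ii).

To finish (i), recall that $f$ is integral over $(x_1\partial_1f,\dots,x_n\partial_nf)$ at the origin. Indeed, along any arc through the origin, the chain rule shows that the order of $f$ is at least the minimum of the orders of the $x_i\partial_if$. Removing $f$ from the generators of $I$ therefore does not change $\lct_0(I)$. The last inequality in (i) follows from the inclusion of the two ideals.
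\end{proof}

\end{document}
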